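\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bbm,tcolorbox,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\IND}{\mathbbm{1}}
\newcommand{\B}{\mathcal{B}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\title{A deterministic Dvoretzky-Milman theorem\\ for permutation invariant norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, deterministically and in polynomial time, one matrix that can replace the gaussian ensemble in the Dvoretzky-Milman Theorem for a whole class of norms at once. For each norm in the class, the first columns of the matrix span an almost Euclidean section whose dimension is proportional to the critical dimension of that norm. Given $2<p<q<2p-2$, the class contains the symmetric spaces whose indices lie strictly between $p$ and $q$.
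\end{abstract}

\section{Introduction}

Let $\|\cdot\|$ be a norm on $\R^n$ with unit ball $K$, and let $G$ be the standard gaussian vector in $\R^n$. Put
\[
\mathcal R(K^\circ)=\sup_{z\neq0}\frac{\|z\|}{\|z\|_2}
\qquad\text{and}\qquad
d^\ast(K)=\left(\frac{\E\|G\|}{\mathcal R(K^\circ)}\right)^2 .
\]
Milman's form of Dvoretzky's Theorem \cite{Mil} states that if $d\le c(\eps)d^\ast(K)$, then a typical $n\times d$ gaussian matrix $A$ satisfies
\begin{equation}\label{eq:DM}
(1-\eps)\E\|G\|\le\|Ax\|\le(1+\eps)\E\|G\|\qquad\text{for every }x\in S^{d-1}.
\end{equation}
Bartl and Mendelson \cite{BM} showed that the \emph{critical dimension} $d^\ast(K)$ is also attained by ensembles that are far from gaussian. The extreme form of their question is whether it can be attained with no randomness at all. Finding explicit Euclidean sections is an old problem; see \cite[Section 2.2]{JS} and \cite[Section 4]{Sz}. As is customary, we call a matrix \emph{explicit} if a deterministic algorithm computes it in time polynomial in $n$.

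No fixed subspace is Euclidean for all norms, so one has to restrict attention to a class. The published constructions that we are aware of are of three kinds.
\begin{itemize}
\item For $\ell_r^n$ with $r$ an even integer, the critical dimension $n^{2/r}$ can be reached, because $\|z\|_r^r$ is a polynomial \cite{Rud,LLR,Sch}.
\item For $\ell_1^n$, one has to give up an unbounded factor, either in the dimension \cite{Ind} or in the distortion \cite{GLR}. Indyk and Szarek \cite{IS} avoid both losses by using $n^{\alpha}$ random bits, for any fixed $\alpha>0$.
\item Fresen \cite{Fre} found an explicit matrix that works for all permutation invariant norms with a bounded basis constant. His sections have dimension of order $\log n$, however large $d^\ast(K)$ may be.
\end{itemize}
Our aim is to combine the two features: one explicit matrix for a class of norms, and the critical dimension for every member of the class.

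\begin{Definition}\label{def:regular}
The body $K$ is \emph{$(p,q,L)$-regular} if its norm is invariant under permutations of the coordinates and, for every $z\in\R^n$,
\begin{equation}\label{eq:regular}
\|z\|\le L\,\mathcal R(K^\circ)\,\|z\|_p
\qquad\text{and}\qquad
\|z\|\le L\,\E\|G\|\cdot n^{-1/q}\|z\|_q .
\end{equation}
\end{Definition}

\begin{tcolorbox}
\begin{Theorem}\label{thm:main}
Let $2<p\le q<2p-2$, $L\geq1$ and $0<\eps<1$. There is a constant $c=c(p,q,L,\eps)>0$ and, for every $n$, an explicit matrix $A$ with $n$ rows that has the following property.

For every $(p,q,L)$-regular body $K\subset\R^n$ and every $1\le d\le c\,d^\ast(K)$, the matrix $A$ has at least $d$ columns, and its first $d$ columns satisfy \eqref{eq:DM}.
\end{Theorem}
\end{tcolorbox}

Thus $A$ depends neither on $K$ nor on $d$. As with a gaussian matrix, the norm only determines how many columns may be used. The algorithm, and the degree of the polynomial that bounds its running time, may depend on $p,q,L$ and $\eps$.

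\begin{Example}
Suppose that $\|\cdot\|$ is invariant under permutations and changes of signs. Set $\lambda(s)=\|e_1+\dots+e_s\|$, and assume that for some $p<p_0\le q_0<q$,
\[
L_0^{-1}(t/s)^{1/q_0}\le\lambda(t)/\lambda(s)\le L_0(t/s)^{1/p_0}\qquad(1\le s\le t\le n).
\]
Let $z^\ast$ be the non-increasing rearrangement of $(|z_i|)$. Then $\|z\|\le\sum_j z^\ast_{2^j}\lambda(2^j)$, and $z^\ast_s\le s^{-1/r}\|z\|_r$ for every $r$. Summing geometric series,
\[
\|z\|\le C\lambda(1)\|z\|_p\qquad\text{and}\qquad\|z\|\le C\lambda(n)n^{-1/q}\|z\|_q .
\]
Since $\mathcal R(K^\circ)\ge\lambda(1)$ and $\E\|G\|\ge\sqrt{2/\pi}\,\lambda(n)$, the body is regular, and $d^\ast(K)$ is of order $(\lambda(n)/\lambda(1))^2$.

For instance, one matrix gives sections of dimension $cn^{2/r}$ in all the spaces $\ell_r^n$ and in all the Lorentz spaces $\ell_{r,1}^n$ with $10\le r\le17$. The same matrix serves Orlicz spaces whose exponent oscillates in that range. In $\ell_r^n$, the dimension $n^{2/r}$ is the largest possible up to a constant \cite{BDGJN}.
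\end{Example}

The source of universality is the same as in \cite{BM} and \cite{Fre}: up to a small error, all the vectors $Ax$ are permutations of one vector. Let $\Phi$ be the gaussian distribution function and define $\gamma\in\R^n$ by $\gamma_i=n\int_{(i-1)/n}^{i/n}\Phi^{-1}(t)\,dt$.

\begin{Theorem}\label{thm:structure}
Let $2<p\le q<2p-2$ and $\eps>0$. There are constants $c,C>0$ that depend on $p,q,\eps$, and an explicit $n\times\lfloor cn^{2/p}\rfloor$ matrix $A$, for which the following holds. For every $d$ and every unit vector $x$ that is supported on the first $d$ coordinates, some permutation of $Ax$ equals
\[
\gamma+u+v,\qquad\text{where}\quad\|u\|_q\le\eps n^{1/q}\quad\text{and}\quad\|v\|_p\le C\sqrt d .
\]
\end{Theorem}

The difficulty is that the two errors are measured with different exponents. The natural deterministic candidate is a tensor power of a small random subspace, as in \cite{IS}. It loses a constant in each factor. More seriously, it has only one exponent: the sets that are a single point in some factors and everything in the others force $p=q$.

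\begin{tcolorbox}
We let the frequencies used in each factor translate the frequencies used in all the later ones. A set that is too thin in some factors can then \emph{borrow} from the factors that follow, through a Stein-Tomas estimate. This creates a polynomial gap between the two exponents. A small part of the gap pays for averaging operators that remove the accumulated constants.
\end{tcolorbox}

Several ingredients come from earlier work. Multiscale sets of frequencies with good alphabets were used by {\L}aba and Wang \cite{LW} in a randomized construction for Fourier restriction. The passage from Fourier decay to restriction is due to Tomas and Stein \cite{Tom}, and $2p-2$ is the exponent in its fractal form \cite{Moc}. Using pseudorandom graphs to equalize the Euclidean norms of blocks at successive scales goes back to \cite{Ind,GLR}. Our last step, a multiplication by signs, is a deterministic counterpart of the second factor in the ensemble of \cite{BM}.

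\begin{Remark}
Theorem \ref{thm:main} does not cover all permutation invariant norms. In particular, it says nothing about sections of $\ell_1^n$ of proportional dimension. Nor does it cover the norms $(\sum_{i\le s}(z_i^\ast)^2)^{1/2}$, which are tied to explicit restricted isometries; see \cite{KM} for recent progress on those. Our subspaces are spanned by sums of characters rather than by characters, so we do not obtain explicit versions of Bourgain's $\Lambda(p)$ sets \cite{Bou}. We make no attempt to control the dependence on $\eps$.
\end{Remark}

\section{Preliminaries and a reduction step}

For a function $f$ on a finite set, $\E f$ is its average, $\|f\|_{L_r}=(\E|f|^r)^{1/r}$, and $\|f\|_r$ is the unnormalized $\ell_r$ norm. Orthonormality refers to $L_2$. The density of a subset $S$ is $\rho(S)=\E\IND_S$. The non-decreasing rearrangement of a vector $z$ is $z^\sharp$, and logarithms are to base $2$. The value of $C$ may change from line to line.

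\subsection{Preliminaries}

If $E$ is a space of functions and $P_E$ is the matrix of the orthogonal projection onto $E$, set
\[
\mu(E,S)=\sup_{f\in E}\frac{\E f^2\IND_S}{\E f^2}
=\|\IND_SP_E\IND_S\|_{2\to2}
=\sup_{{\rm supp}\,g\subset S}\frac{\|P_Eg\|_2^2}{\|g\|_2^2}.
\]
This quantity is monotone in $E$, subadditive in $S$, and subadditive with respect to orthogonal sums of spaces.

The assumption $q<2p-2$ allows us to fix exponents, with $\sigma$ rational, for which
\begin{equation}\label{eq:exponents}
0<\sigma<\sigma'<1-\frac2p\le1-\frac2q<\tau'<\tau<\frac{2\sigma}{1+\sigma}.
\end{equation}
Most of the article is devoted to the following estimate.

\begin{Theorem}\label{thm:mass}
There are a constant $C$ and a power of four $Q$, depending only on $p$ and $q$, such that the following holds. For every $N=Q^m$ there is an explicit orthonormal system $f_1,\dots,f_{\lfloor N^{2/p}\rfloor}$ on a set of $N$ points such that, for every $d$ and every $S$,
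\begin{equation}\label{eq:mass}
\mu\big({\rm span}(f_1,\dots,f_d),S\big)\le C\left(\rho(S)^{\tau'}+\frac dN|S|^{\sigma'}\right).
\end{equation}
\end{Theorem}

\subsection{A reduction step}

Let us deduce Theorems \ref{thm:main} and \ref{thm:structure} from Theorem \ref{thm:mass}. Fix $q'>q$ with $1-2/q'<\tau'$.

We use the Margulis-Gabber-Galil expanders (see \cite[Theorem 8.2]{HLW}): if $N$ is a square, there are eight explicit permutations of an $N$-point set whose average has norm at most $5\sqrt2/8<1$ on the mean-zero functions. Taking all words of length $k$ gives $\Delta=8^k$ permutations $\pi_1,\dots,\pi_\Delta$, for which that norm is at most $\lambda_\Delta=(5\sqrt2/8)^k$.

Given $\Delta$ and a large $n$, let $N$ be the largest power of $Q$ with $2^\Delta N\le n/\Delta$. For a function $g$ on $N$ points, consider the $2^\Delta N$ numbers
\[
\frac1{\sqrt\Delta}\sum_{i=1}^\Delta\eps_i\,g(\pi_ix),\qquad x\in\{1,\dots,N\},\quad(\eps_i)\in\{-1,1\}^\Delta .
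\]
Let $Jg\in\R^n$ list each of them $\lfloor n/(2^\Delta N)\rfloor$ times, followed by at most $n/\Delta$ zeros. By the inequalities of Khintchine and Jensen,
\begin{equation}\label{eq:J}
\|Jg\|_{L_r}\le\sqrt r\,\|g\|_{L_r}\qquad(r\ge2).
\end{equation}

\begin{Lemma}\label{lem:clt}
For every $C_0$ and $\eps>0$ there is $\Delta$ such that, for all $n\ge\Delta2^\Delta$ and all $g$ with $\|g\|_{L_{q'}}\le C_0$,
\[
\big\|(Jg)^\sharp-\|g\|_{L_2}\gamma\big\|_{L_q}\le\eps .
\]
\end{Lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples along which $\Delta\to\infty$ and $\|g\|_{L_2}$ tends to a limit $b$. Fix $\Lambda>0$ and put $g_1=g\IND_{\{|g|\le\Lambda\}}$ and $b_x^2=\Delta^{-1}\sum_ig_1^2(\pi_ix)$. Then
\[
\prod_{i=1}^\Delta\cos\Big(\frac{t\,g_1(\pi_ix)}{\sqrt\Delta}\Big)=e^{-t^2b_x^2/2}+O\Big(\frac{t^4\Lambda^4}{\Delta}\Big)
\qquad\text{and}\qquad
\E_x|b_x^2-\E g_1^2|\le\lambda_\Delta\Lambda^2 .
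\]
Moreover, $\|g-g_1\|_{L_2}^2\le C_0^{q'}\Lambda^{2-q'}$. Let $\Delta\to\infty$ and then $\Lambda\to\infty$. Using \eqref{eq:J}, the characteristic function of the empirical distribution of $Jg$ tends to $e^{-t^2b^2/2}$.

By \eqref{eq:J} again, the moments of order $q'$ are bounded. Hence the convergence to $N(0,b^2)$ holds in the Wasserstein distance $\mathcal W_q$ \cite[Theorem 6.9]{Vil}, which is the $L_q$ distance between the quantile functions. By Jensen's inequality on each interval $(\frac{i-1}n,\frac in]$, that distance dominates $\|(Jg)^\sharp-b\gamma\|_{L_q}$. As $\|\gamma\|_{L_q}\le\sqrt q$, we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $f=\sum_{i\le d}x_if_i$. By \eqref{eq:mass}, applied to the $s$ largest coordinates of $|f|$,
\[
f_s^\ast\le C\left((N/s)^{(1-\tau')/2}+\sqrt d\,s^{-(1-\sigma')/2}\right).
\]
Since $(1-\tau')/2<1/q'$ and $(1-\sigma')/2>1/p$, we may write $f=g+g'$ with $\|g\|_{L_{q'}}\le C_0$ and $\|g'\|_p\le C_0\sqrt d$, where $C_0=C_0(p,q)$.

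Choose $\Delta$ by Lemma \ref{lem:clt} and let the columns of $A$ be the vectors $Jf_i$. There are enough of them because $n\le Q\Delta2^\Delta N$. For small $n$ there is nothing to prove, provided that $c$ is small.

Permute the coordinates so that $Jg$ is non-decreasing. Then $Ax=\gamma+u+v$, where
\[
u=Jg-\|g\|_{L_2}\gamma\qquad\text{and}\qquad v=Jg'+(\|g\|_{L_2}-1)\gamma .
\]
The bound on $u$ is Lemma \ref{lem:clt}. Also $|\|g\|_{L_2}-1|\le\|g'\|_{L_2}\le\|g'\|_{L_p}$, and therefore $\|v\|_p\le2\sqrt p\,(n/N)^{1/p}\|g'\|_p\le C\sqrt d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:structure} with $\eps/(3L)$ in place of $\eps$. By \eqref{eq:regular}, $d^\ast(K)\le pL^2n^{2/p}$. Thus, if $c$ is small, the condition $1\le d\le c\,d^\ast(K)$ implies that $A$ has at least $d$ columns and that $n$ is as large as we wish. By permutation invariance and \eqref{eq:regular},
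\[
\big|\|Ax\|-\|\gamma\|\big|\le\|u\|+\|v\|\le\frac\eps3\E\|G\|+CL\,\mathcal R(K^\circ)\sqrt d\le\frac{2\eps}3\E\|G\| .
\]
In the same way, $|\E\|G\|-\|\gamma\||\le L\,\E\|G\|\cdot\E\|G^\sharp-\gamma\|_{L_q}$. The last factor tends to $0$ with $n$, by the law of large numbers in $\mathcal W_q$.
\end{proof}

\section{Chains of characters}\label{sec:chains}

In this section we build spaces of characters that exhibit the two exponents $\sigma$ and $\tau$, up to a small power of the size of the group.

The last inequality in \eqref{eq:exponents} says that $(1-\tau)\sigma/\tau>(1-\sigma)/2$. Hence there are integers $\ell_0$ and $\nu$, depending only on $p$ and $q$, such that
\begin{equation}\label{eq:ell}
\frac{(1-\tau)\sigma}{\tau}\,\ell\ge\frac{1-\sigma}2(\ell+1)\quad\text{for all }\ell\ge\ell_0,
\qquad\text{and}\qquad(1-\tau)\nu\ge\ell_0 .
\end{equation}
Let $w$ be an integer and let $\delta>0$. Both are specified in Section \ref{sec:construction}. Throughout, $Q$ is sufficiently large in terms of all the other parameters, and $Q^\sigma$ and $Q^{1-\sigma}$ are powers of four.

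Let $F=\mathbb F_2^{\log Q}$ and write $F=\Omega\times\Omega'$, where $|\Omega|=Q^{1-\sigma}$ and $|\Omega'|=Q^\sigma$. The characters of $F^m$ are $\chi_a(x)=(-1)^{\langle a,x\rangle}$. The indices $1,\dots,m$ are called \emph{sites}, and the \emph{top} of a nonzero $z\in F^m$ is the largest site $t$ with $z_t\ne0$. For a set of frequencies $Y$, we write $P_Y$ for the projection onto the span of $(\chi_a)_{a\in Y}$.

\subsection{A tree of bounded size}

Consider maps $\xi_j\colon\Omega^j\to\Omega'$ for $1\le j\le w$. For $0\le i\le k\le w$ and $\beta\in\Omega^i$, set
\[
Y(\beta,k)=\Big\{\big(y_j,\xi_j(y_1,\dots,y_j)\big)_{i<j\le k}\ :\ y\in\Omega^k\text{ extends }\beta\Big\}\subset F^{k-i}.
\]

\begin{Lemma}\label{lem:tree}
The maps $\xi_j$ can be chosen so that, for all $i<k$ and $\beta\in\Omega^i$, the set $Y=Y(\beta,k)$ has the following properties.
\begin{enumerate}
\item[(1)] If the last coordinate of $z\in F^{k-i}$ is nonzero, then $|\E_{a\in Y}\chi_a(z)|\le Q^\delta|Y|^{-1/2}$.
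\item[(2)] If $g$ is supported in $S\subset F^{k-i}$ and $Z=Y(\beta,k-1)\times F$, then
\[
\|P_Yg\|_2^2\le Q^\delta\left(Q^{-\sigma}\|P_Zg\|_2^2+\rho(S)\|g\|_2^2\right).
\]
\end{enumerate}
\end{Lemma}

The proof of (2) is Maurey's empirical method, in the spirit of \cite{RV}. The maps $\xi_j$ form a finite object that does not depend on $n$, so a probabilistic proof does no harm.

\begin{proof}
Choose all the values of the maps independently and uniformly. Fix $i,k,\beta$ and condition on $\xi_1,\dots,\xi_{k-1}$. Then $Z$ is partitioned into cells of size $Q^\sigma$, and $Y$ consists of one independent uniform point from each cell. It suffices to show that each property fails with probability at most $Q^{-2w}$.

Write the last coordinate of $z$ as $(z',z'')\in\Omega\times\Omega'$. If $z''=0$, the average in (1) vanishes, as one sees by summing over $y_k$. Otherwise it is an average of independent symmetric signs. Thus (1) follows from Hoeffding's inequality and the union bound.

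For (2), put $M=w\log Q$ and $s=|S|$. Assume that $\|g\|_2=1$ and let $\hat g(a)=\sum_xg(x)\chi_a(x)$, so that $|\hat g|\le\|g\|_1\le\sqrt s$. Let $\lambda$ be a power of two in $[Q^{-w},\sqrt s]$.

The function $g$ is a convex combination of $0$ and the functions $\pm\sqrt s\,\IND_{\{x\}}$. By sampling and Hoeffding's inequality, there is an average $g'$ of $\lceil CMs/\lambda^2\rceil$ such functions with $\|\hat g-\hat g'\|_\infty\le\lambda/4$. The set $U=\{|\hat g'|\ge3\lambda/4\}$ satisfies
\[
\{|\hat g|\ge\lambda\}\subset U\subset\{|\hat g|\ge\lambda/2\},
\]
and it belongs to a deterministic family of at most $\exp(CM^2s/\lambda^2)$ sets.

For a fixed $U$, the expectation of $\exp|Y\cap U|$ is at most $\exp(2Q^{-\sigma}|Z\cap U|)$. By Markov's inequality and the union bound, with the required probability,
\[
|Y\cap U|\le2Q^{-\sigma}|Z\cap U|+CM^2s/\lambda^2
\]
for all $s$, $\lambda$ and $U$. On that event,
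\[
\lambda^2\,|\{a\in Y:|\hat g(a)|\ge\lambda\}|\le8Q^{-\sigma}\sum_{a\in Z}\hat g(a)^2+CM^2s .
\]
There are at most $CM$ values of $\lambda$, and the frequencies with $|\hat g|<Q^{-w}$ contribute at most $1$ to $\sum_{a\in Y}\hat g(a)^2$. Summing over $\lambda$ and dividing by $Q^{k-i}$ gives (2), because $CM^3\le Q^\delta$.
\end{proof}

\subsection{Chains and their Fourier decay}

A \emph{layout} divides the sites into \emph{windows} and \emph{check sites}. A window consists of $w$ consecutive sites, and any two windows are separated by at least $\nu$ check sites.

A \emph{chain} is a layout together with a map $\alpha_{B,t}\colon\Omega^w\to F$ for every window $B$ and every site $t>\max B$. For $y_B\in\Omega^w$, let $V_B(y_B)$ be the frequency that
\begin{itemize}
\item vanishes at the sites before $B$,
\item equals the point of $Y(\emptyset,w)$ given by $y_B$ on $B$, and
\item equals $\alpha_{B,t}(y_B)$ at each site $t$ after $B$.
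\end{itemize}
For $y=(y_B)_B$, put
\[
V(y)=\sum_BV_B(y_B).
\]
We regard $y$ as having one entry in $\Omega$ at each window site. The first $k$ coordinates of $V(y)$ depend only on the entries $y_{\le k}$, and they determine those entries. Let $X_k$ be the span of the corresponding characters of $F^k$.

If an interval of sites $(i,k]$ contains $\ell$ window sites, put
\[
h(i,k)=(1-\sigma)\ell\qquad\text{and}\qquad r(i,k)=k-i-h(i,k).
\]
Thus $\dim X_k=Q^{h(0,k)}$. A window site contributes $\sigma$ to $r$, and a check site contributes $1$. Finally, set
\[
\psi_B(z)=1+\max_{0\le i<w}\ \max_{\beta\in\Omega^i}\ |\Omega|^{(w-i)/2}\,\Big|\E_{y_B\text{ extends }\beta}\ \chi_{V_B(y_B)}(z)\Big| .
\]

\begin{Lemma}\label{lem:decay}
For every layout on $m$ sites, one can find the maps $\alpha_{B,t}$ in time polynomial in $Q^m$ so that, whenever $z$ has top $t$ and $0\le i<t$,
\begin{equation}\label{eq:decay}
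\prod_{B:\ i<\max B<t}\psi_B(z)\le Q^{\delta(t-i)} .
\end{equation}
\end{Lemma}

\begin{proof}
Fix an even integer $u\ge3(w+1)/\delta$. For $\max B<t$, let
\[
\Sigma(B,t)=\sum_z\ \prod_{B':\ \max B\le\max B'<t}\psi_{B'}(z)^u ,
\]
where $z$ ranges over the vectors with top $t$ that vanish before $B$. Go through the sites $t$ in increasing order, and for each $t$ through the windows in decreasing order. When $(B,t)$ is reached, $\alpha_{B,t}$ is the only map in $\Sigma(B,t)$ that has not been chosen. Among its boundedly many possible values, take one that minimizes $\Sigma(B,t)$.

If $\alpha_{B,t}$ were uniformly random, the numbers $\chi_{V_B(y_B)}(z)$ would be independent symmetric signs, because $z_t\neq0$. By Khintchine's inequality, the expectation of $\psi_B(z)^u$ would be at most $2^u(1+wQ^wu^{u/2})\le Q^{2w}$. The other factors depend neither on $\alpha_{B,t}$ nor on the coordinates of $z$ that precede the next window. By induction on the number of windows,
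\[
\Sigma(B,t)\le Q^{3(t-\min B+1)} .
\]
If $B$ is the first window in \eqref{eq:decay}, then $t-\min B+1\le(w+1)(t-i)$. Taking $u$-th roots completes the proof.
\end{proof}

From now on all chains are assumed to satisfy \eqref{eq:decay}. That property is preserved when a chain is restricted to an interval of sites that does not cut a window.

\subsection{The two exponents}

For $S\subset F^m$, let $\rho_i(S)$ be the largest density of a slice $S_v=\{x\in F^i:(x,v)\in S\}$, where $v\in F^{m-i}$. In particular, $\rho_m(S)=\rho(S)$.

\begin{tcolorbox}
\begin{Proposition}\label{prop:chain}
For every chain, every initial segment $(0,m]$ of its sites and every $S\subset F^m$,
\[
\mu(X_m,S)\le Q^{4\delta m}\max_{0\le i\le m}Q^{-r(i,m)}\rho_i(S)^\tau .
\]
\end{Proposition}
\end{tcolorbox}

Let $a_1,\dots,a_m\in[0,1]$ and write $a(i,k)=\sum_{i<j\le k}a_j$. A set has \emph{type} $(a_j)$ if, for every $j$, once the coordinates after $j$ are fixed, the $j$-th coordinate takes at most $Q^{1-a_j}$ values on the set. Let $\mu_j$ be the maximum of $\mu(X_j,S)$ over the sets $S\subset F^j$ of type $(a_1,\dots,a_j)$, and let $\mu_0=1$.

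\begin{Lemma}\label{lem:steps}
Let $0\le i<j\le m$.
\begin{enumerate}
\item[(1)] If $(i,j]$ is contained in a window, then
\[
\mu_j\le\mu_i\,Q^{2\delta(j-i)}\max_{i\le k\le j}Q^{-a(i,k)-r(k,j)} .
\]
\item[(2)] In all cases,
\[
\mu_j\le\mu_i\,Q^{3\delta(j-i)}\max_{i\le k\le j}Q^{-a(i,k)+\frac12h(i,k)-r(k,j)} .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $S\subset F^j$ have the given type, and write points as $(x,v)\in F^i\times F^{j-i}$. Every slice $S_v$ has type $(a_1,\dots,a_i)$. The projection $S'$ of $S$ onto $F^{j-i}$ has type $(a_{i+1},\dots,a_j)$.

(1) Expand $f\in X_j$ in the characters of $F^i$. Up to a character in $v$, the coefficient indexed by $y_{\le i}$ is a function of $v$ with spectrum in a set $Y(\beta,\cdot)$, where $\beta$ is the part of $y_{\le i}$ that lies in the window. For fixed $v$, the function $f(\cdot,v)$ belongs to $X_i$, and its mean square is the sum of the squares of these coefficients. Therefore
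\[
\mu(X_j,S)\le\mu_i\max_\beta\|\IND_{S'}P_{Y(\beta,\cdot)}\IND_{S'}\|_{2\to2}.
\]
Now iterate Lemma \ref{lem:tree}(2). The projection $P_Z$ acts on each slice as the projection for the shorter tree, and the slices of $S'$ over the sites $(i,k]$ have density at most $Q^{-a(i,k)}$. Hence the last norm is at most
\[
Q^{\delta(j-i)}\sum_{k=i}^jQ^{-\sigma(j-k)-a(i,k)} .
\]
It remains to note that $j-i+1\le Q^{\delta(j-i)}$.

(2) View $P_{X_j}$ as a block matrix indexed by pairs $(v,v')$. The block $(v,v')$ is a Fourier multiplier on $F^i$ that is supported on the spectrum of $X_i$. Its value at the frequency indexed by $y_{\le i}$ is
\[
Q^{-r(i,j)}\,\E\big[\chi_{V(y)}(z)\,\big|\,y_{\le i}\big],
\]
where $z$ equals $v+v'$ on $(i,j]$ and vanishes elsewhere.

The conditional average factors over the windows. Suppose that $z$ has top $k$. The windows after $k$ contribute $1$. The window containing $k$, if there is one, is controlled by Lemma \ref{lem:tree}(1). The earlier windows that meet $(i,k]$ are controlled by \eqref{eq:decay}. Thus the average is at most $Q^{2\delta(k-i)-h(i,k)/2}$ in absolute value. After restriction to $S_v\times S_{v'}$, the block has norm at most
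\[
\mu_i\,Q^{-r(i,j)+2\delta(k-i)-\frac12h(i,k)} .
\]
For $v=v'$ the same bound holds with $k=i$.

Given $v$, there are at most $Q^{k-i-a(i,k)}$ points $v'\in S'$ for which $v+v'$ has top $k$. Apply the Schur test to the matrix of the norms of the blocks, and recall that $k-i=r(i,k)+h(i,k)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chain}]
\ \\[0.3em]
\underline{\bf Step 1:} \emph{Borrowing.}
Fix a type. Call an interval $(i,k]$ \emph{thin} if $\tau a(i,k)>r(i,k)$. If a thin interval contains $\ell$ window sites, then
\begin{equation}\label{eq:thin}
(1-\tau)\,a(i,k)\ge\frac{(1-\tau)\sigma}\tau\,\ell\ge\frac12h(i,k).
\end{equation}
Suppose that $(i,k]$ is thin for every $i<k<j$. We claim that
\begin{equation}\label{eq:claim}
\mu_j\le\mu_i\,Q^{3\delta(j-i)}\,Q^{-\min\{\tau a(i,j),\ r(i,j)\}} .
\end{equation}
For $i\le k<j$, \eqref{eq:thin} gives $a(i,k)-\frac12h(i,k)\ge\tau a(i,k)\ge r(i,k)$. So in both parts of Lemma \ref{lem:steps}, the terms with $k<j$ are at most $Q^{-r(i,j)}$. If $(i,j]$ lies in a window, the claim follows from part (1). Otherwise, by part (2), it is enough to check that
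\begin{equation}\label{eq:close}
(1-\tau)\,a(i,j)\ge\tfrac12h(i,j).
\end{equation}

If $j$ is a check site, then $h(i,j)=h(i,j-1)$, and $(i,j-1]$ is either thin or empty. Thus \eqref{eq:close} follows from \eqref{eq:thin}.

If $j$ is a window site, then $j\ge i+2$. The site $i+1$ is a window site too, since a single check site is never thin. The two sites lie in different windows, so the thin interval $(i,j-1]$ contains $\ell'\ge\nu$ check sites. Let $\ell$ be the number of its window sites. Thinness gives $\tau(\ell+\ell')>\ell'$, whence $\ell>(1-\tau)\nu\ge\ell_0$. By the first inequality in \eqref{eq:thin} and by \eqref{eq:ell},
\[
(1-\tau)\,a(i,j-1)\ge\tfrac12(1-\sigma)(\ell+1)=\tfrac12h(i,j).
\]
This proves \eqref{eq:close}, and with it \eqref{eq:claim}.

Starting from $0$, cut $(0,m]$ into intervals, ending each one as soon as it fails to be thin. Only the last interval can be thin. Multiplying the estimates \eqref{eq:claim}, there is some $0\le i\le m$ for which
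\begin{equation}\label{eq:type}
\mu_m\le Q^{3\delta m}\,Q^{-\tau a(0,i)-r(i,m)} .
\end{equation}

\noindent\underline{\bf Step 2:} \emph{Pigeonholing.}
For $j=1,\dots,m$ in turn, split each current piece of $S$ as follows. For every value of the coordinates after $j$, count the values of the $j$-th coordinate that occur in the piece, and sort by the smallest power of two that is at least this number.

Later splittings keep or discard whole slices. So we end with at most $(1+\log Q)^m$ pieces, and each piece has a type $(a_j)$ for which the nonzero counts at site $j$ lie between $\frac12Q^{1-a_j}$ and $Q^{1-a_j}$. For that type, $Q^{-a(0,i)}\le2^m\rho_i(S)$ for every $i$. Sum \eqref{eq:type} over the pieces and use $2(1+\log Q)\le Q^\delta$.
\end{proof}

Since $\rho_i(S)\le\min\{1,Q^{m-i}\rho(S)\}$ and $r(i,m)\ge\sigma(m-i)$, Proposition \ref{prop:chain} gives
\begin{equation}\label{eq:crude}
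\mu(X_m,S)\le Q^{4\delta m}\rho(S)^\sigma .
\end{equation}
If the last $b$ sites are check sites, then treating $i\ge m-b$ and $i<m-b$ separately gives
\begin{equation}\label{eq:run}
\mu(X_m,S)\le Q^{4\delta m}\big(\rho(S)^\tau+Q^{-b}\big).
\end{equation}

\section{The construction}\label{sec:construction}

The factor $Q^{4\delta m}$ is harmless unless $S$ is very large or very small. To handle those two cases we pass to a subspace, on which Proposition \ref{prop:chain} is needed only for an initial segment whose length is adapted to $S$.

\vspace{0.5em}
\noindent\underline{The parameters.}
Fix $0<\kappa\le1/5$ with $\sigma+4\kappa<\sigma'$, and put $\sigma_1=\sigma+3\kappa$. Next choose an integer $W\ge\max\{8,2/\kappa\}$ that is large in terms of $p$ and $q$, and set $w=W\nu$. Then choose $\delta$ small in terms of $p,q,W$, and finally choose $Q$. We may assume that $m$ is large in terms of all of these, since for bounded $N=Q^m$ any orthonormal system satisfies \eqref{eq:mass}.

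\vspace{0.5em}
\noindent\underline{The layout.}
A \emph{segment} is a window followed by $\nu$ check sites. \emph{Stage} $k$ consists of $W2^k$ segments followed by a \emph{closing run} of $w2^k$ check sites. Lay out the stages $1,\dots,T$, where $T$ is maximal so that they fit into the first $(1-\kappa)m$ sites. Insert into stage $T$ as many further segments as still fit there, and then prolong its closing run up to site $m$.

Let $m_k$ be the last site of stage $k$, so that $m_T=m$. A direct count shows that
\begin{equation}\label{eq:mk}
Ww2^k\le m_k\le8Ww2^k,\qquad\text{and hence}\qquad m_{k}\le16m_{k-1} .
\end{equation}
The proportion of check sites in any initial segment of $(0,m]$ is at most $2/W+2\kappa\le3\kappa$. Thus $r(0,i)\le\sigma_1i$. Since $\rho_i(S)\le\min\{1,|S|Q^{-i}\}$ and $\sigma_1<\tau$,
\begin{equation}\label{eq:prefix}
Q^{r(0,i)}\rho_i(S)^\tau\le|S|^{\sigma_1}\qquad(0\le i\le m).
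\end{equation}

Append $m$ \emph{auxiliary} check sites $m+1,\dots,2m$, and apply Lemma \ref{lem:decay} to the whole layout. Our functions are defined on $F^m$. The auxiliary sites serve only to order them. Vectors are extended by zeros whenever necessary.

\vspace{0.5em}
\noindent\underline{Registers and shifts.}
For $2\le k\le T$, the first $2^k$ windows of stage $k-1$ form the $k$-th \emph{register}. All other windows are \emph{free}. We write $y=(b,t)$, where $b\in\B_0$ lists the entries in the free windows and $t=(t_2,\dots,t_T)$ lists the entries in the registers.

The variable $t_k$ takes $D_k=Q^{(1-\sigma)w2^k}$ values. Put $D_{\le k}=\prod_{2\le l\le k}D_l$ and $D=D_{\le T}$. By \eqref{eq:mk},
\begin{equation}\label{eq:D}
D_k\ge Q^{(1-\sigma)m_k/(8W)},\qquad D_{\le k}\le Q^{2m_k/W},\qquad N^{1-\sigma'}\le|\B_0|\le N^{1-\sigma}.
\end{equation}

Identify the range of $t_k$ with the field of order $D_k$. Write $(t_k^{2e-1},\dots,t_k^3,t_k)$ in binary coordinates, where $e$ is the least integer for which there are enough bits to fill stage $k$, and delete the superfluous leading bits. This defines a vector $\theta_k(t_k)$ that is supported on stage $k$. Put $\theta_1=0$. The shifts have two properties.
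\begin{enumerate}
\item[(S1)] If $t_k\neq t_k'$, then the top of $\theta_k(t_k)+\theta_k(t_k')$ lies in the closing run of stage $k$.
\item[(S2)] Every nontrivial character $\chi$ of the group of stage $k$ satisfies
\[
|\E_{t_k}\chi(\theta_k(t_k))|\le\zeta_k:=Q^{-(1-\sigma)m_k/(32W)} .
\]
\end{enumerate}
The first holds because the closing run contains the bits of $t_k$ itself. The second follows from the Carlitz-Uchiyama bound \cite{CU}: for a polynomial $P$ of odd degree over the field of order $D_k$, one has $|\sum_t(-1)^{{\rm Tr}P(t)}|\le(\deg P-1)\sqrt{D_k}$. Here $e$ is bounded in terms of $W$ and $\sigma$, by \eqref{eq:D}.

\vspace{0.5em}
\noindent\underline{The functions.}
Let $V^k(y)$ be the sum of $V_B(y_B)$ over the windows of stage $k$. For $b\in\B_0$ and $x\in F^m$, define
\begin{equation}\label{eq:fb}
f_b(x)=\frac1{\sqrt D}\sum_t\ \prod_{k=1}^T\chi_{V^k(b,t)}\big(x+\theta_k(t_k)\big).
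\end{equation}
Each summand is $\pm\chi_{V(b,t)}(x)$. Therefore the functions $f_b$ are orthonormal and belong to $X_m$.

Define $\B_0\supset\B_1\supset\dots\supset\B_m$ as follows. The set $\B_j$ consists of those $b\in\B_{j-1}$ at which the coordinate $m+j$ of $\sum_{B\text{ free}}V_B(b_B)$ takes its most frequent value on $\B_{j-1}$ (break ties lexicographically). Put
\[
E_j={\rm span}\{f_b:b\in\B_j\}\qquad\text{and}\qquad\eta_j=\frac{|\B_0|}{Q^jN}=\frac{Q^{-r(0,m+j)}}D .
\]
Then $\dim E_j\ge\eta_jN$. Enumerate the functions $f_b$ so that every $\B_j$ is an initial segment. All of this takes time polynomial in $N$.

\begin{Proposition}\label{prop:three}
Let $S\subset F^m$ be nonempty, and set $s=|S|$ and $\rho=s/N$. For every $0\le j\le m$:
\begin{align}
\mu(E_0,S)&\le C\rho^{\tau'}\qquad\text{if }\rho\ge N^{-\kappa};\label{eq:large}\\
\mu(E_j,S)&\le N^{5/W}\big(\rho^\tau+\eta_js^{\sigma_1}\big);\label{eq:middle}\\
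\mu(E_j,S)&\le C\eta_js^{\sigma'}+sN^{4/W-\tau}.\label{eq:small}
\end{align}
\end{Proposition}

The three estimates are proved in the next three sections.

\begin{proof}[Proof of Theorem \ref{thm:mass}]
Given $d\le N^{2/p}$, let $j$ be maximal with $\eta_j\ge\max\{d/N,N^{-\tau'}\}$. By \eqref{eq:D}, such a $j$ exists and $j<m$. The first $d$ functions belong to $E_j$, and
\[
\eta_js^{\sigma'}\le Q\Big(\frac dNs^{\sigma'}+\rho^{\tau'}\Big).
\]
So it suffices to show that $\mu(E_j,S)\le C(\rho^{\tau'}+\eta_js^{\sigma'})$. Let $c_0=(\tau-\tau')/2$, and recall that $W$ is large in terms of $p$ and $q$.

If $\rho\ge N^{-\kappa}$, use \eqref{eq:large}. If $s\le N^{c_0}$, use \eqref{eq:small}, in which the last term is at most $N^{-\tau'}\le\rho^{\tau'}$. In the remaining case, $N^{5/W}\le\min\{\rho^{\tau'-\tau},s^{\sigma'-\sigma_1}\}$, and \eqref{eq:middle} applies.
\end{proof}

\section{Large sets---proof of \eqref{eq:large}}

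Let $f\in E_0$ with $\E f^2=1$. Let $g_k$ be the average of $f^2$ over the coordinates in the stages $1,\dots,k$. It is a function of the later coordinates, and $g_T=1$. The purpose of the shifts is to make every $g_k$ almost constant.

\begin{Lemma}\label{lem:flat}
With $c_1=\sigma(1-\sigma)/(128W)$, we have $\E|g_{k-1}-g_k|\le Q^{-c_1m_k}$ for $2\le k\le T$.
\end{Lemma}

\begin{proof}
Write $f=\sum_bc_bf_b$. Fix the coordinates of $x$ after stage $k$, and denote its coordinates in stage $k$ by $v$. Let $y'$ be the part of $y$ in the stages before $k$, and let $y''$ be the rest.

In \eqref{eq:fb}, the product of the factors with index less than $k$ depends on $y$ only through $y'$. As a function of the first $m_{k-1}$ coordinates it is a character up to sign, and distinct $y'$ give distinct characters. The other factors do not depend on those coordinates. By Parseval's identity,
\[
g_{k-1}(v)=\frac1D\sum_{y'}\Big(\sum_{y''}c_b\prod_{l\ge k}\chi_{V^l(y)}\big(x+\theta_l(t_l)\big)\Big)^2 .
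\]
The inner sum depends on $y'$ only through its free part $b'$ and through $t_k$. The factors with $l>k$ depend neither on $v$ nor on $t_k$. Hence the inner sum equals $H_{b'}(v+\theta_k(t_k))$, where $H_{b'}$ belongs to the space of the chain formed by stage $k$ alone. It follows that
\[
g_{k-1}(v)=\E_{t_k}\Psi\big(v+\theta_k(t_k)\big),
\]
where $\Psi$ is a positive multiple of $\sum_{b'}H_{b'}^2$ and $\E\Psi=g_k$. We may assume that $g_k>0$.

Let $U=\{\Psi>g_k/\zeta_k\}$, so that $\rho(U)\le\zeta_k$. Applying \eqref{eq:crude} to each $H_{b'}$,
\[
\E\Psi\IND_U\le Q^{4\delta m_k}\zeta_k^\sigma g_k .
\]
On the other hand, $\|\Psi\IND_{U^c}\|_{L_2}\le g_k\zeta_k^{-1/2}$. By (S2), averaging over the shifts multiplies the $L_2$ norm of a mean-zero function by at most $\zeta_k$. Therefore
\[
\E_v|g_{k-1}(v)-g_k|\le\big(\zeta_k^{1/2}+2Q^{4\delta m_k}\zeta_k^\sigma\big)g_k\le Q^{-c_1m_k}g_k ,
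\]
provided that $4\delta\le c_1$. Now average over the remaining coordinates.
\end{proof}

For every $v\in F^{m-m_k}$, the slice $f(\cdot,v)$ belongs to $X_{m_k}$. Since $\mu\le1$,
\[
\E f^2\IND_S\le\E_v\,g_k(v)\mu(X_{m_k},S_v)\le\E|g_k-1|+\E_v\,\mu(X_{m_k},S_v).
\]
The closing run of stage $k$ has at least $c_1m_k$ sites, and that of stage $T$ has at least $\kappa m$ sites. By Lemma \ref{lem:flat}, \eqref{eq:run} and Jensen's inequality,
\[
\mu(E_0,S)\le
\begin{cases}
CQ^{4\delta m_k}\big(\rho^\tau+Q^{-c_1m_k}\big)&\text{for }k<T,\\
Q^{4\delta m_k}\big(\rho^\tau+N^{-\kappa}\big)&\text{for }k=T.
\end{cases}
\]
Let $k$ be the least index with $Q^{-c_1m_k}\le\rho$, and let $k=T$ if there is none. Either $k=1$ or $Q^{c_1m_{k-1}}<1/\rho$. By \eqref{eq:mk}, $Q^{m_k}\le C\rho^{-16/c_1}$ in both cases. Thus, for $\rho\ge N^{-\kappa}$,
\[
\mu(E_0,S)\le C\rho^{\tau-64\delta/c_1}\le C\rho^{\tau'},
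\]
because $\delta$ is chosen after $W$. \qed

\section{Intermediate sets---proof of \eqref{eq:middle}}

For a value $t$ of the registers, let $E_j^t$ be the span of the characters $\chi_{V(b,t)}$ of $F^m$ with $b\in\B_j$. The space $E_j$ is contained in the orthogonal sum of these $D$ spaces.

For fixed $t$, the coordinates $m+1,\dots,m+j$ of $V(b,t)$ are the same for all $b\in\B_j$. So there is a character $\chi$ of $F^j$ such that $f(x)\chi(v)$ belongs to $X_{m+j}$ whenever $f\in E_j^t$. Consequently,
\[
\mu(E_j,S)\le D\,\mu(X_{m+j},S\times F^j).
\]
Now $\rho_i(S\times F^j)$ equals $\rho$ when $i\ge m$, and it equals $\rho_i(S)$ when $i\le m$. By Proposition \ref{prop:chain} and \eqref{eq:prefix},
\[
\mu(E_j,S)\le DN^{8\delta}\big(\rho^\tau+Q^{-r(0,m+j)}s^{\sigma_1}\big)\le D^2N^{8\delta}\big(\rho^\tau+\eta_js^{\sigma_1}\big).
\]
This gives \eqref{eq:middle}, as $D\le N^{2/W}$ and $8\delta\le1/W$. \qed

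\section{Small sets---proof of \eqref{eq:small}}

Here we examine the entries of the projections. For $v\in F^j$, placed on the first $j$ auxiliary sites, let
\[
P^v(x,x')=\frac1N\sum_{b\in\B_0}f_b(x)f_b(x')\prod_{B\text{ free}}\chi_{V_B(b_B)}(v).
\]
Then $P^0=P_{E_0}$. Expanding the indicator of $\B_j$ in characters,
\begin{equation}\label{eq:Pj}
P_{E_j}=Q^{-j}P^0+Q^{-j}\sum_{v\neq0}\pm P^v .
\end{equation}
Put $\varphi_B(z)=\E_{y_B}\chi_{V_B(y_B)}(z)$, and note that $|\varphi_B|\le\min\{1,|\Omega|^{-w/2}\psi_B\}$. After inserting \eqref{eq:fb}, the sum over $b$ factors over the free windows:
\begin{equation}\label{eq:kernel}
P^v(x,x')=\frac{\eta_0}D\sum_{t,t'}\pm\prod_{l=1}^T\Pi_l\big(x+x'+\theta_l(t_l)+\theta_l(t_l')+v\big).
\end{equation}
Here $\Pi_l$ is the product of the $\varphi_B$ over the free windows of stage $l$. The signs come from the registers, and they depend on $t,t',x,x'$.

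\vspace{0.8em}
\noindent\underline{\bf Step 1:} \emph{The terms with $v\neq0$.}
In this case the argument of every $\Pi_l$ has its top at an auxiliary site. Apply \eqref{eq:decay} separately to each of the last $W$ stages, at a cost of $N^{2\delta}$ for each. By \eqref{eq:mk}, the earlier stages occupy at most $8\cdot2^{-W}m\le m/W$ sites. If $\delta\le1/(2W^2)$, each product in \eqref{eq:kernel} is therefore at most $N^{2/W}|\B_0|^{-1/2}$ in absolute value. By \eqref{eq:D},
\[
|P^v(x,x')|\le DN^{2/W}\frac{|\B_0|^{1/2}}N\le N^{4/W-(1+\sigma)/2}\le N^{4/W-\tau},
\]
where we used that $\tau<2\sigma/(1+\sigma)\le(1+\sigma)/2$. This accounts for the last term in \eqref{eq:small}. In view of \eqref{eq:Pj}, it remains to prove that
\begin{equation}\label{eq:E0}
\mu(E_0,S)\le C\eta_0s^{\sigma'} .
\end{equation}

\noindent\underline{\bf Step 2:} \emph{Removing the late registers.}
Stage $l$ has at least $W2^{l-1}$ free windows. Let $c_2=(1-\sigma)/256$ and assume that $\delta\le 2c_2$ and $W\ge2/c_2$. By \eqref{eq:decay} and \eqref{eq:mk},
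\begin{equation}\label{eq:Pi}
\begin{aligned}
|\Pi_{l-1}(z)|&\le Q^{-2c_2m_l}&&\text{if the top of $z$ lies in stage $l\ge2$},\\
|\Pi_l(z)|&\le Q^{-2c_2m_l}&&\text{if the top of $z$ lies in the closing run of stage $l$}.
\end{aligned}
\end{equation}

Take $v=0$ in \eqref{eq:kernel}. Consider a term with $t\ne t'$, and let $l$ be the largest index with $t_l\ne t'_l$. If the top of $x+x'$ lies in a stage $l'\ge l$, apply the first bound in \eqref{eq:Pi} to $\Pi_{l'-1}$. The shift in its argument is supported on stage $l'-1$, so it does not change the top. Otherwise $x+x'$ vanishes from stage $l$ onwards, and by (S1) the second bound applies to $\Pi_l$. In both cases the product is at most $Q^{-2c_2m_l}$.

There are at most $DD_{\le l}$ pairs $(t,t')$ with a given $l$. By \eqref{eq:D}, together they contribute at most $\eta_0Q^{-c_2m_l}$ to each entry.

Fix $1\le k\le T$ and consider the terms in which $t_l=t_l'$ for all $l>k$. Split each $f_b$ according to the value of $(t_l)_{l>k}$. The resulting parts are orthogonal elements of $X_m$ with mean square $D_{\le k}/D$. Hence these terms add up to $D_{\le k}/D$ times the projection onto a subspace of $X_m$. We conclude that
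\begin{equation}\label{eq:late}
\mu(E_0,S)\le\frac{D_{\le k}}D\,\mu(X_m,S)+s\eta_0\sum_{k<l\le T}Q^{-c_2m_l}.
\end{equation}

\noindent\underline{\bf Step 3:} \emph{Localization.}
The entries of $P_{X_m}$ are $D\eta_0\prod_B\varphi_B(x+x')$. Those for which $x+x'$ is supported on the first $k$ stages form a block diagonal matrix, whose blocks equal $D\eta_0Q^{r(0,m_k)}P_{X_{m_k}}$. By \eqref{eq:Pi}, the other entries are at most $D\eta_0Q^{-c_2m_k}$, and there are none if $k=T$. Apply Proposition \ref{prop:chain} and \eqref{eq:prefix} to each block. Then \eqref{eq:late} becomes
\[
\mu(E_0,S)\le\eta_0D_{\le k}\Big(Q^{4\delta m_k}s^{\sigma_1}+CsQ^{-c_2m_k}\IND_{\{k<T\}}\Big).
\]
Let $k$ be the least index with $Q^{c_2m_k}\ge s$, and let $k=T$ if there is none. By \eqref{eq:mk}, $Q^{m_k}\le Cs^{16/c_2}$. Using \eqref{eq:D},
\[
\mu(E_0,S)\le C\eta_0\,s^{\sigma_1+\frac{16}{c_2}\left(\frac2W+4\delta\right)} .
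\]
The constants $c_2$ and $\sigma'-\sigma_1$ do not depend on $W$ or on $\delta$. So the exponent is at most $\sigma'$ for our choice of the parameters. This proves \eqref{eq:E0}, and completes the proof of Proposition \ref{prop:three}. \qed

\end{document}
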